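# Koszul duality forces purity, and a counterexample to the Soergel–Lunts conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Achar and Kitchen proved that the winnowed category of mixed Hodge modules on a smooth variety with an affine even stratification is Koszul and gives a grading on perverse sheaves. We find the exact range of this theorem for complete varieties stratified by affine spaces. It holds if and only if the intersection complexes have pure stalks, and otherwise perverse sheaves admit no Koszul grading at all. Two explicit threefolds show that purity is strictly weaker than evenness and can fail. The same obstruction to formality gives a normal projective counterexample to the Soergel–Lunts conjecture.

## 1. Introduction

### 1.1. Setting

Fix a field $\mathbb F\subset\mathbb R$. Varieties are complex and may be singular. An *affine stratification* of $X$ is a finite partition into locally closed subvarieties $X_s\cong\mathbb C^{d_s}$ such that each closure $\overline{X_s}$ is a union of strata and its intersection complex $\mathrm{IC}_s$ has constant cohomology sheaves on strata. Any Whitney stratification by affine spaces qualifies. Write $t\le s$ if $X_t\subset\overline{X_s}$.

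Let $\mathcal D$ be the bounded derived category of $\mathbb F$-sheaves constructible for the stratification, and let $\mathcal P\subset\mathcal D$ be the perverse heart. Then $\mathcal P$ has enough projectives and $D^b\mathcal P\simeq\mathcal D$ [BGS, 3.3.1–3.3.2].

Let $\mathcal M$ be the category of mixed Hodge modules $M$ with $\operatorname{rat}M\in\mathcal P$. Let $\mathcal L_s\in\mathcal M$ be the standard lift of $\mathrm{IC}_s$, of weight $d_s$, and put $I_s=\mathcal L_s[-d_s]$. The stratification is

- *pointwise pure* if every stalk $H^i(I_s)_x$ is pure of weight $i$;
- *even* if every such stalk vanishes for odd $i$ and is a sum of copies of $\mathbb F(-i/2)$ for even $i$.

We define the *winnowing* $\mathcal W$ in a way that does not require evenness. An object is a sequence $(M_n,\partial_n)_{n\in\mathbb Z}$, where the $M_n\in\mathcal P$ are semisimple and almost all zero, $\partial_n\in\operatorname{Ext}^1(M_n,M_{n-1})$, and $\partial_{n-1}\partial_n=0$. Morphisms are sequences of maps commuting with $\partial$. The weight filtration gives a functor
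$$\beta:\mathcal M\to\mathcal W,\qquad M\mapsto\big(\operatorname{rat}\operatorname{gr}^W_nM,\ [\operatorname{rat}(W_nM/W_{n-2}M)]\big)_n .$$
In the even case, $\mathcal W$ is the winnowing of [AK] with a square root of the Tate twist adjoined (§4.4).

Finally, let $L$ be the sum of the simple perverse sheaves, and regard $E=\operatorname{Hom}^\bullet(L,L)$ as a dg algebra with zero differential. We call $\mathcal D$ *formal* if there is a triangulated equivalence $\mathcal D\simeq\operatorname{Perf}(E)$ sending $L$ to $E$. This holds whenever the dg algebra $\operatorname{REnd}(L)$ is formal. We use the same definition for the equivariant derived category of an action with finitely many orbits.

### 1.2. Previous results

Beilinson, Ginzburg and Soergel proved Koszulity for $\ell$-adic sheaves under an evenness hypothesis, and for mixed Hodge modules on full flag varieties [BGS, 4.4.4, 4.5.4]; see also [AR].

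For smooth $X$ with an even stratification, Achar and Kitchen proved that the winnowing is Koszul, that it has a degrading functor $\zeta$ to $\mathcal P$, and that $\mathcal D$ is formal [AK, §§5–6]. They asked whether $\zeta\beta$ can be matched with $\operatorname{rat}$. They obtained this for $\mathbb F=\mathbb R$, and on a subcategory for full flag varieties [AK, §7].

Schnürer proved formality over $\mathbb R$ assuming pointwise purity [Sch, Theorem 3]. Soergel and Wendt proved Koszulity for perverse motives on pointwise pure affine Whitney–Tate stratifications [SW, §11]. Ho and Li constructed graded lifts of $\ell$-adic sheaves without purity assumptions [HL].

These Koszulity and formality results give sufficient conditions. I know of no earlier converse.

### 1.3. Results

**Theorem A.** *Let $X$ be a complete variety with an affine stratification. The following are equivalent.*

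- **(a)** *The stratification is pointwise pure.*
- **(b)** *There are a finite-dimensional Koszul algebra $A$ and equivalences $\mathcal W\simeq\operatorname{gmod}A$ and $\mathcal P\simeq\operatorname{mod}A$ such that the functor $\zeta:\mathcal W\to\mathcal P$ forgetting the grading satisfies $\zeta\beta\cong\operatorname{rat}$.*
- **(c)** *$\mathcal P\simeq\operatorname{mod}A$ for some finite-dimensional Koszul algebra $A$.*
- **(d)** *$\mathcal D$ is formal.*
- **(e)** *For every $s$, $\ \dim IH^\bullet(\overline{X_s})=\sum_t\dim H^\bullet(\mathrm{IC}_s)_{x_t}$, where $x_t\in X_t$.*

*The implications (a)⇒(b)⇒(c)⇒(d) hold without completeness.*

The implication (a)⇒(b) contains both main theorems of [AK]. It removes their smoothness, parity and Tate hypotheses, and gives compatibility with $\operatorname{rat}$ over every $\mathbb F$. Its proof builds on the methods of [BGS] and [Sch].

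The principal new assertion is the converse. In (c) and (d), neither the grading nor the equivalence is assumed to be related to weights.

**Theorem B.** *For $\epsilon\in\{0,1\}$, the threefold*
$$X^\epsilon=\{z^{10}+xy^9+\epsilon\,x^2y^2w^6+x^4w^6+x^9t=0\}\subset\mathbb P^4$$
*has an affine stratification with four strata. On $X^0$ all the conditions of Theorem A hold, although one stalk has odd cohomology that is not of Tate type. On $X^1$ all of them fail.*

The Soergel–Lunts conjecture is the equivariant counterpart of (d). It asserts that $D^b_G(X)$ is formal whenever a reductive group $G$ acts on a projective variety $X$ with finitely many orbits; see [Lu, 0.1.3], [So, §4], and the statements in [Sch, §1] and [Jo, §1]. Known cases include toric varieties [Lu], smooth complete symmetric varieties [Gu], flag varieties [Sch] and toroidal group embeddings [Jo]. See also [SVW].

**Theorem C.** *There is a normal irreducible projective variety of dimension $15$, on which $\mathrm{SL}_2^5$ acts with finitely many orbits, whose equivariant derived category is not formal over any field of characteristic zero. Hence the Soergel–Lunts conjecture is false.*

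The example is singular and not spherical. We make no claim about the conjecture for smooth or spherical varieties.

## 2. An obstruction to formality

In this section $\mathcal D$ may also be the equivariant derived category of an action with finitely many orbits. In that case the strata are the orbits and cohomology is equivariant.

For a locally closed union of strata $j:T\hookrightarrow X$, put
$$H_T(M,N)=H^\bullet\big(T,j^!\mathcal Hom(M,N)\big)=\operatorname{Hom}^\bullet(j^*M,j^!N).$$
If $T'\subset T$ is a closed union of strata, there is a long exact sequence
$$\cdots\to H^i_{T'}\to H^i_T\to H^i_{T\setminus T'}\to H^{i+1}_{T'}\to\cdots.\tag{1}$$
For $Z\subset X$ closed, the image of $H_Z(M,N)\to H_X(M,N)$ consists exactly of the morphisms that factor through an object supported on $Z$.

A *semisimple complex* is a finite sum of shifts of simple perverse sheaves.

**Lemma 1.** *Suppose $\mathcal D$ is formal. Let $Z$ be a closed union of strata, and let $M,N$ be semisimple complexes. Then the image of $H_Z(M,N)\to H_X(M,N)$ is spanned by morphisms that factor through shifts of simple perverse sheaves supported on $Z$.*

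*Proof.* By additivity we may take $M=N=L$. Use the equivalence to identify $\mathcal D$ with $\operatorname{Perf}(E)$ and $\operatorname{Hom}^\bullet(L,L)$ with $E$. Let $e\in E$ be the projector onto the simple summands of $L$ supported on $Z$.

The objects supported on $Z$ form the thick subcategory generated by $eE$. The functor $-\otimes^{\mathbf L}_E(E/EeE)$ kills $eE$, so it kills all these objects. On endomorphisms of the free module it induces the quotient map $E\to E/EeE$. Hence any endomorphism factoring through an object supported on $Z$ lies in $EeE$. ∎

## 3. Formality implies purity

Let $X$ have an affine stratification. We use Saito's six operations and their weight estimates [Sa]. For complexes of mixed Hodge modules, $H_T(M,N)$ denotes the group computed on underlying sheaves, with its natural mixed Hodge structure. The maps in (1) and composition of morphisms respect these structures.

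For a graded mixed Hodge structure $H$, define its part of *excess* $m$ by
$$H_{(m)}=\bigoplus_i\operatorname{gr}^W_{i+m}H^i.$$
This is an exact functor. Excess is additive under tensor products and unchanged by the twists $(n)[2n]$. The sequence (1) becomes
$$(H_{T\setminus T'})_{(m+1)}\to(H_{T'})_{(m)}\to(H_T)_{(m)}\to(H_{T\setminus T'})_{(m)}\to(H_{T'})_{(m-1)}.\tag{2}$$
In particular, every excess occurring in $H_T$ occurs in $H_{X_t}$ for some $X_t\subset T$.

Let $j_t:X_t\to X$ and $a:X_t\to\mathrm{pt}$ be the natural maps. The adjunction map $a^*a_*j_t^*I_s\to j_t^*I_s$ is an isomorphism, because it is one on underlying complexes. So the stalk of $I_s$ is a constant graded mixed Hodge structure along $X_t$. Let $V_{s,t}$ be its graded dual.

Since $I_s$ is pure of weight $0$, the excesses of $V_{s,t}$ are nonnegative. Pointwise purity says that they are all zero. Verdier duality $\mathbb DI_s\cong I_s(d_s)[2d_s]$ computes $j_t^!I_s$ and gives, up to twists $(n)[2n]$,
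$$H_{X_t}(\mathbb F_X,I_s)\cong V_{s,t},\qquad H_{X_t}(I_u,I_s)\cong V_{u,t}\otimes V_{s,t}.\tag{3}$$
If $X$ is complete, then $H_X(\mathbb F_X,I_s)=IH^\bullet(\overline{X_s})$ has excess zero.

### Proof of (a)⇔(e)

By (2), (3) and induction on the number of strata,
$$\dim IH^\bullet(\overline{X_s})=\dim H_X(\mathbb F_X,I_s)_{(0)}\le\sum_t\dim(V_{s,t})_{(0)}\le\sum_t\dim V_{s,t}.$$
So (e) implies (a). Conversely, under (a) all connecting maps vanish, because they lower excess. Both inequalities are then equalities. ∎

### Proof of (d)⇒(a)

We pair an extremal class with itself, so that its excess doubles and it cannot cancel. A similar doubling appears in the work of Mazorchuk and Ovsienko on algebras with duality [MO].

Suppose (a) fails. Choose $s$ minimal such that $I_s$ has an impure stalk. Let $\delta>0$ be the largest excess in any $V_{s,t}$, and choose $t$ minimal among the strata where it occurs. Then $t<s$. Put $Z=\overline{X_t}$ and $\partial Z=Z\setminus X_t$. These choices ensure that:

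- $V_{u,v}$ has excess zero for all $u\le t$ and all $v$;
- $V_{s,v}$ has excess at most $\delta$ for all $v$, and at most $\delta-1$ for $v<t$.

*Step 1: an endomorphism of excess $2\delta$.* Consider the pair $(I_s,I_s)$. By (3), $(H_{X_t})_{(2\delta)}\ne0$, while $H_{\partial Z}$ has excess at most $2\delta-2$. By (2), $(H_Z)_{(2\delta)}$ surjects onto $(H_{X_t})_{(2\delta)}$, so it is nonzero. It injects into $(H_X)_{(2\delta)}$, because $(H_{X\setminus Z})_{(2\delta+1)}=0$. Thus the image $J$ of $H_Z(I_s,I_s)$ in $H_X(I_s,I_s)$ satisfies $J_{(2\delta)}\neq0$.

*Step 2: factorization.* By Lemma 1, $J$ is contained in the image of the composition map
$$\bigoplus_{u\le t}H_X(I_u,I_s)\otimes H_X(I_s,I_u)\to H_X(I_s,I_s).$$
So excess $2\delta$ occurs in the source. By (3), both tensor factors have excess at most $\delta-1$ when $u<t$, and at most $\delta$ when $u=t$. Therefore
$$H_Z(I_t,I_s)_{(\delta)}=H_X(I_t,I_s)_{(\delta)}\ne0.$$

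*Step 3: an impure class in intersection cohomology.* The last group injects into $H_{X_t}(I_t,I_s)_{(\delta)}$, since $H_{\partial Z}(I_t,I_s)_{(\delta)}=0$. The canonical morphism $\mathbb F_X\to I_t$ is an isomorphism on $X_t$. Hence this injection factors through $H_Z(\mathbb F_X,I_s)_{(\delta)}$, which is therefore nonzero.

Finally, $H_{X\setminus Z}(\mathbb F_X,I_s)_{(\delta+1)}=0$, so (2) gives $H_X(\mathbb F_X,I_s)_{(\delta)}\neq0$. This contradicts the purity of $IH^\bullet(\overline{X_s})$. ∎

## 4. Purity implies Koszulity

Here $X$ need not be complete. For $M,N\in\mathcal M$, write $\underline{\operatorname{Ext}}^i(M,N)=H^i_X(M,N)$ and $\underline{\operatorname{Hom}}=\underline{\operatorname{Ext}}^0$. We use two known facts.

1. Every morphism of mixed Hodge structures $\mathbb F\to\underline{\operatorname{Ext}}^i(M,N)$ comes from a morphism $M\to N[i]$ in the derived category of mixed Hodge modules. This is due to Saito; see [AK, §3.3].
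2. The weight filtration of mixed Hodge structures has a splitting over $\mathbb F$ that is functorial and compatible with tensor products. It is obtained from Deligne's splitting over $\mathbb C$ by descent [CH, §§3–4].

Fix such a splitting. The underlying space of every mixed Hodge structure is then graded by weight.

### 4.1. Lifting projectives

Let $P_s$ be the projective cover of $\mathrm{IC}_s$. As in [BGS] and [Sch], we lift $P_s\to\mathrm{IC}_s$ to a surjection $\tilde P_s\to\mathcal L_s$ in $\mathcal M$.

Suppose that $M$ lifts $P_s/\operatorname{rad}^nP_s$, starting with $M=\mathcal L_s$ for $n=1$. Put $H_t=\underline{\operatorname{Ext}}^1(M,\mathcal L_t)$. By fact 1, the identity maps of the $H_t$ come from an extension of $M$ by $\bigoplus_tH_t^\vee\otimes\mathcal L_t$. As a vector space, $H_t=\operatorname{Hom}(\operatorname{rad}^nP_s,\mathrm{IC}_t)$. So this universal extension lifts $P_s/\operatorname{rad}^{n+1}P_s$. The process ends because $P_s$ has finite length.

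### 4.2. The graded algebra

Define
$$A=\bigoplus_{s,t}\underline{\operatorname{Hom}}(\tilde P_t,\tilde P_s),\qquad \Phi(M)=\bigoplus_t\underline{\operatorname{Hom}}(\tilde P_t,M).$$
Place the weight $w$ part of a summand in degree $d_s-d_t-w$ in $A$, and in degree $-d_t-w$ in $\Phi(M)$. By fact 2, $A$ is a graded algebra and $\Phi$ is an exact functor to graded right $A$-modules.

The projective generator $\bigoplus P_s$ gives an equivalence $\mathcal P\simeq\operatorname{mod}A$. Under it, $\Phi$ followed by forgetting the grading is $\operatorname{rat}$.

Suppose $M$ is pure of weight $n$. Then $\operatorname{rat}M$ is semisimple, so $\underline{\operatorname{Hom}}(\tilde P_t,M)=\underline{\operatorname{Hom}}(\mathcal L_t,M)$. This space has weight $n-d_t$, because the evaluation map $\underline{\operatorname{Hom}}(\mathcal L_t,M)\otimes\mathcal L_t\to M$ is an injective morphism in $\mathcal M$. So $\Phi(M)$ lies in degree $-n$. By exactness, every $M\in\mathcal M$ satisfies
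$$\Phi(W_nM)=\Phi(M)_{\ge-n}.\tag{4}$$

The isomorphism $\underline{\operatorname{Hom}}(M,N)\cong\operatorname{Hom}_A(\Phi M,\Phi N)$ takes weight $w$ to degree $-w$. The same holds for higher Ext groups. To see this, iterate the evaluation surjection $\bigoplus_t\underline{\operatorname{Hom}}(\tilde P_t,M)\otimes\tilde P_t\to M$ to obtain a resolution $Q^\bullet\to M$ in $\mathcal M$ with each $\operatorname{rat}Q^i$ projective. Then $\Phi Q^\bullet$ is a graded projective resolution of $\Phi M$. By dimension shifting, $\underline{\operatorname{Hom}}(Q^\bullet,N)$ computes $\underline{\operatorname{Ext}}^\bullet(M,N)$ with its mixed Hodge structure.

### 4.3. Proof of (a)⇒(b)⇒(c)⇒(d)

Assume (a). By (2) and (3), $H_X(I_s,I_t)$ has excess zero. Equivalently, $\underline{\operatorname{Ext}}^i(\mathcal L_s,\mathcal L_t)$ is pure of weight $i+d_t-d_s$.

The simple module $\Phi\mathcal L_s$ lies in degree $-d_s$. Shift it to degree zero. By §4.2, the $i$-th term of its minimal graded projective resolution then has its top in degree $i$. For $i=1$ this says that $\operatorname{rad}A/\operatorname{rad}^2A$ lies in degree one. Thus $A$ is nonnegatively graded, $A_0=\prod_s\mathbb F$, and $A$ is Koszul.

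In particular $A$ is quadratic, with relations $R\subset A_1\otimes_{A_0}A_1$. For semisimple modules $M,M'$, the Koszul resolution gives
$$\operatorname{Ext}^1_A(M,M')=\operatorname{Hom}_{A_0}(M\otimes_{A_0} A_1,M'),\qquad \operatorname{Ext}^2_A(M,M')=\operatorname{Hom}_{A_0}(M\otimes_{A_0} R,M').$$
Up to sign, the Yoneda product is composition followed by restriction to $R$ [BGS, §2.10].

An object of $\mathcal W$ is therefore a sequence of $A_0$-modules $M_n$ with maps $M_n\otimes_{A_0} A_1\to M_{n-1}$ satisfying the relations $R$. This is exactly a graded $A$-module with $M_n$ in degree $-n$. Hence $\mathcal W\simeq\operatorname{gmod}A$. By (4), this equivalence takes $\beta$ to $\Phi$, so $\zeta\beta\cong\operatorname{rat}$. This proves (b), which plainly implies (c).

Assume (c). Then $\mathcal D\simeq D^b(\operatorname{mod}A)$. Place $L$ in degree zero and take its linear projective resolution. The endomorphism dg algebra of this resolution has an extra grading, and its cohomology lies on the diagonal. Such a dg algebra is formal [Sch, Proposition 4]. Since $L$ generates $\mathcal D$, we obtain (d). This completes the proof of Theorem A. ∎

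### 4.4. Comparison with Achar–Kitchen

Suppose $X$ is smooth and the stratification is even. Up to isomorphism, objects of the winnowing $\mathrm{MHM}^{\diamondsuit}_{\mathscr S}(X)$ of [AK] are sequences as in §1.1, with $M_n$ a sum of Tate twists of the $\mathcal L_s$ of weight $n$ and with extensions taken in mixed Hodge modules. There are no nonzero homotopies between such sequences.

By [AK, Corollary 4.2], $\operatorname{rat}$ is bijective on $\operatorname{Ext}^i$ from weight $n$ to weight $n-i$. So their category is the full subcategory of $\mathcal W$ in which $\mathrm{IC}_s$ occurs in $M_n$ only for $n\equiv d_s\pmod 2$. By the parity vanishing in [AK, Lemma 4.1], $\mathcal W$ is the direct sum of this subcategory and its shift. Hence $\mathcal W\simeq\mathrm{MHM}^{\diamondsuit}_{\mathscr S}(X)^{1/2}$, compatibly with $\beta$.

## 5. Proof of Theorem B

On $X^\epsilon$, the equation $x=0$ forces $z=0$. Take the strata
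$$X_3=\{x\ne0\},\quad X_2=\{x=0,\ y\ne0\},\quad X_1=\{x=y=0,\ w\ne0\},\quad X_0=\{x=y=w=0\}.$$
Then $X_i\cong\mathbb C^i$; for $X_3$, solve for $t$. The closures of the three smaller strata are linear spaces. The threefold is smooth along $X_3\cup X_2$, since the $x$-derivative of its equation is $y^9$ on $X_2$. So only the stalks of $I_3$ along $X_1$ and $X_0$ need attention.

In the chart $w=1$ the equation is
$$z^{10}+xy^9+\epsilon x^2y^2+ux^4=0,\qquad u=1+x^5t.$$
Near $X_1$, multiply it by $u^{4/3}$ and use the analytic coordinates $(u^{7/12}x,\ u^{1/12}y,\ u^{2/15}z,\ t)$. This identifies the stratified threefold, locally along $X_1$, with the product of a line and the slice $t=0$,
$$\Sigma_\epsilon=\{z^{10}+xy^9+\epsilon x^2y^2+x^4=0\}.$$
Hence $\mathrm{IC}_3$ is constructible and the stratification is affine.

The origin is an isolated hypersurface singularity of $\Sigma_\epsilon$, so it is normal. The stalk of $I_3$ along $X_1$ is $\mathbb F$ in degree zero and $H^1$ of the link of this singularity in degree one. As a mixed Hodge structure, the latter is $H^1$ of the exceptional curve of a resolution, by the decomposition theorem.

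**The case $\epsilon=0$.** The surface $\Sigma_0$ is weighted homogeneous, with weights $(15,5,6)$ on $(x,y,z)$. So $H^1$ of the link is $H^1(C)$, where $C=(\Sigma_0\setminus0)/\mathbb C^*$ is a smooth projective curve.

Setting $x=1$ shows that $C$ is birational to $\{z^{10}+y^9+1=0\}/\mu_{15}$. The invariants are generated by $p=z^5$ and $q=y^3$, so $C$ is the elliptic curve $p^2+q^3+1=0$. The stalk in degree one thus has Hodge types $(1,0)$ and $(0,1)$. It is pure, odd, and not of Tate type.

Purity at $X_0$ now follows from (2) and (3). For $m>0$, the group $(V_{3,0})_{(m)}$ lies between
$$H_{X^0\setminus X_0}(\mathbb F,I_3)_{(m+1)}=0\quad\text{and}\quad IH^\bullet(X^0)_{(m)}=0.$$
So (a) holds.

**The case $\epsilon=1$.** The quotient of $\Sigma_1$ by $\mu_5$, acting on $z$, is the double plane
$$p^2+x(y^9+xy^2+x^3)=0.$$
Its branch curve has four smooth branches at the origin: $x=0$, $x=-y^7+\cdots$, and $x=\pm iy+\cdots$.

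Seven blow-ups separate them and produce a chain of exceptional curves with multiplicities $4,6,\dots,16$. Each end of the chain meets two branches. All these multiplicities are even, so the normalized double cover is branched only along the four strict transforms, and it is smooth. Each end curve has irreducible preimage, and each of the five middle curves splits in two.

The exceptional curve is therefore a cycle of twelve rational curves. Its $H^1$ is nonzero of weight zero. This group is the $\mu_5$-invariant part of $H^1$ of the link of $\Sigma_1$, so (a) fails.

Theorem A now gives both assertions. ∎

## 6. Proof of Theorem C

We first construct a variety with finitely many orbits on which a cohomology class with supports dies. This cannot happen when all orbits have attractive slices [BJ]. We then turn that class into a violation of Lemma 1.

Sheaves have coefficients in a field $k$ of characteristic zero. Weight arguments are made over $\mathbb Q$, and their topological conclusions extend to $k$.

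### 6.1. A sixfold with finitely many orbits

**Proposition 2.** *Let $G=\mathrm{SL}_2\times\mathrm{SL}_2$. There exist a normal irreducible projective $G$-variety $X$ of dimension $6$ with finitely many orbits, an invariant effective Cartier divisor $P\subset X$, and an equivariant projective resolution $\pi:\tilde X\to X$, such that*
$$H^3_G(\tilde X)\to H^3_G(\tilde X\setminus\pi^{-1}P)$$
*is not surjective.*

*Proof.* **Construction.** Let $\Delta_1,\Delta_2,\Delta_3\subset(\mathbb P^1)^3$ be the partial diagonals and $\Delta$ the small diagonal. The $\mathrm{SL}_2$-orbits are an open orbit with finite stabilizer, $O_0=\Delta$, and $O_i=\Delta_i\setminus\Delta$ for $i=1,2,3$.

Put $V=(\mathbb P^1)^3\times(\mathbb P^1)^3$, with open $G$-orbit $V^\circ$. Let $D_i$ and $D'_i$ be the pullbacks of $\Delta_i$ from the two factors. Set
$$a_1=a_2=(-2,-1),\qquad a_3=(7,3),\qquad a_0=a_1+a_2+a_3=(3,1),$$
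and let $b_i$ be $a_i$ with its coordinates exchanged. These vectors have three properties:

- all their coordinates are nonzero;
- each $a_i$ is linearly independent of each $b_j$;
- $a_0$ is independent of $a_i$, and $b_0$ of $b_i$, for $i\ne0$.

Define a pair of divisors on $V$ by
$$(\Lambda_1,\Lambda_2)=\sum_{i=1}^3(a_iD_i+b_iD_i').$$
Let $\Pi=\mathbb P(\mathcal O\oplus\mathcal O(\Lambda_1))\times_V\mathbb P(\mathcal O\oplus\mathcal O(\Lambda_2))$. This equivariant $\mathbb P^1\times\mathbb P^1$-bundle contains an open $(\mathbb C^*)^2$-torsor $T$. The canonical rational sections of the two line bundles give an equivariant section $\sigma:V^\circ\to T$.

Let $X$ be the normalization of the closure of $\sigma(V^\circ)$ in $\Pi$. Let $P$ be the pullback of the divisor $\Pi\setminus T$.

**Resolution.** Blow up $\Delta$ in both factors of $V$. The boundary becomes a simple normal crossings divisor. Its cone complex has rays $e_0,f_0$ for the exceptional divisors, and rays $e_i,f_i$ for the strict transforms of $D_i,D_i'$. The maximal cones are
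$$\langle e_0,e_i,f_0,f_j\rangle,\qquad 1\le i,j\le3.$$
The orders of vanishing of the two components of $\sigma$ are given by the map $\ell$ to $\mathbb R^2$ that is linear on cones and satisfies $\ell(e_i)=a_i$ and $\ell(f_i)=b_i$.

Choose a regular projective subdivision such that, on every cone, each coordinate of $\ell$ is either nonnegative or nonpositive. It defines a smooth projective toroidal modification $\tilde X$ with simple normal crossings boundary [KKMS]. The group $G$ acts on $\tilde X$, because $\tilde X$ is the normalized blow-up of a monomial ideal in the invariant boundary divisors.

By the sign condition, $\sigma$ extends to a morphism $\tilde X\to\Pi$. This induces $\pi:\tilde X\to X$. The stratum of a cone $\tau$ maps into $T$ if $\ell|_\tau=0$, and into $\Pi\setminus T$ otherwise.

**Finiteness of orbits.** Since normalization is finite, it suffices to treat the closure of $\sigma(V^\circ)$. Over $V^\circ$ it is a single orbit.

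Each $O_i$ contains a point fixed by the diagonal torus of $\mathrm{SL}_2$. At that point, the torus acts by one and the same root on the fibres of those $\mathcal O(\Delta_h)$ for which $\Delta_h$ contains the point, and trivially on the others. So it acts on the fibre of $\Pi$ through the cocharacter $\pm2a_i$. In the second factor the cocharacter is $\pm 2b_j$.

Over $O_i\times O_j$, the two cocharacters are independent. The stabilizer therefore has finitely many orbits on the whole fibre $\mathbb P^1\times\mathbb P^1$.

Over the product of $O_i$ with the open orbit, the strata of $\tilde X$ correspond to nonzero cones inside some $\langle e_0,e_h\rangle$, where $\ell$ is injective. So the closure of $\sigma(V^\circ)$ meets the fibre only in its toric boundary. The cocharacter $a_i$ has both coordinates nonzero, so it has finitely many orbits on that boundary. The remaining case is symmetric.

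**A cycle of divisors.** Put $U=\tilde X\setminus\pi^{-1}P$. This is the preimage of $T$, so $U\to T$ is proper. By the computation above, $O=T|_{\Delta\times\Delta}$ is a single orbit $G/H$. It has dimension $4$, and the identity component $H^\circ$ is unipotent.

For $i,j\in\{1,2\}$, the kernel of $\ell$ on $\langle e_0,e_i,f_0,f_j\rangle$ is the cone spanned by
$$r_i=8e_i+5e_0+f_0\qquad\text{and}\qquad r'_j=8f_j+e_0+5f_0.$$
These four cones form a cycle with rays $r_1,r'_1,r_2,r'_2$. By the sign condition, they are unions of cones of the subdivision. The rays of the subdivided cycle give distinct irreducible boundary divisors $Z_h\subset U$, indexed by $h\in\mathbb Z/n$ with $n\ge4$, such that $Z_h\cap Z_{h+1}\ne\emptyset$.

All these rays have positive $e_0$ and $f_0$ coefficients, so each $Z_h$ maps properly to $O$. Thus $Z_h=G\times^HC_h$, where $C_h$ is a smooth projective curve whose components are permuted transitively by $H$. It follows that
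$$H^2_G(Z_h)=H^2(C_h)^{H/H^\circ}$$
is one-dimensional and is detected by degree. The class of $Z_h\cap Z_{h+1}$ has the same degree $n_h=\#(C_h\cap C_{h+1})>0$ on $C_h$ and on $C_{h+1}$.

**An impure class.** The Leray spectral sequence of $V^\circ\subset U$ is a spectral sequence of mixed Hodge structures [De]:
$$E_2^{p,q}=\bigoplus_{|J|=q}H^p_G(Z_J)(-q)\ \Longrightarrow\ H_G^{p+q}(V^\circ).$$
Here $Z_J$ runs over the $q$-fold intersections of boundary components of $U$, and $d_2$ is the alternating sum of Gysin maps.

Orient the edges of the cycle consistently. By the degree computation,
$$\gamma=\sum_h n_h^{-1}\,1_{Z_h\cap Z_{h+1}}\in E_2^{0,2}$$
is a nonzero element of $\ker d_2$. It has weight $4$.

Since $V^\circ$ is an orbit with finite stabilizer, $H^2_G(V^\circ)=0$. So $d_3\gamma$ is nonzero in $E_3^{3,0}$, which is a quotient of $H^3_G(U)$. Thus weight $4$ occurs in $H^3_G(U)$.

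On the other hand, $BG$ is $3$-connected. So $H^3_G(\tilde X)$ embeds in $H^3(\tilde X)$ and is pure of weight $3$. The restriction map is therefore not surjective. ∎

### 6.2. Squaring

Let $M=\pi_*k_{\tilde X}$. It is a semisimple complex by the equivariant decomposition theorem [BL, 5.3]. By Proposition 2 and (1), the map $H_P(k_X,M)\to H_X(k_X,M)$ is not injective.

The multiplication and unit of the algebra $M$ give maps $M\to\mathcal Hom(M,M)\to M$ whose composite is the identity. So there is a nonzero homogeneous class
$$\theta\in\ker\big(H_P(M,M)\to H_X(M,M)\big).$$

Let $G'=G\times G$ act on $Y=X\times X$, and put
$$N=M\boxtimes M,\qquad \Omega_1=P\times X,\qquad \Omega_2=X\times P,\qquad\Omega=\Omega_1\cup\Omega_2.$$
By the Künneth formula, $\theta\otimes\theta$ is a nonzero element of $H_{\Omega_1\cap\Omega_2}(N,N)$. It maps to zero in both $H_{\Omega_1}(N,N)$ and $H_{\Omega_2}(N,N)$. The Mayer–Vietoris sequence for supports shows that
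$$H_{\Omega_1}(N,N)\oplus H_{\Omega_2}(N,N)\to H_\Omega(N,N)\quad\text{is not surjective.}\tag{5}$$

### 6.3. The counterexample

The divisor $\Omega$ is the zero set of an invariant section $f$ of an equivariant line bundle $\mathcal N$ on $Y$. Write elements of $\mathfrak{sl}_2$ as $\xi=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$. In the bundle of lines in $(\mathfrak{sl}_2\otimes\mathcal N)\oplus\mathcal O_Y$, consider
$$Q=\{[\xi:z]\ :\ a^2+bc=f^2z^2\}.$$
It is flat over the normal variety $Y$, and its fibres are smooth quadric surfaces or cones over a smooth conic. So $Q$ is normal, irreducible and projective, of dimension $14$.

Let a fifth copy of $\mathrm{SL}_2$ act on $\xi$ by conjugation, and let $B$ be its upper triangular subgroup. A smooth fibre is $\mathbb P^1\times\mathbb P^1$ with the diagonal action. A singular fibre is the nilpotent cone together with a conic at infinity. In both cases $B$ has five orbits on the fibre.

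Hence $G'\times\mathrm{SL}_2=\mathrm{SL}_2^5$ has finitely many orbits on
$$Q\times\mathbb P^1\cong\mathrm{SL}_2\times^BQ.$$
This is the variety of Theorem C. The induction equivalence [BL, 2.6.3] identifies its equivariant derived category with $D^b_{G'\times B}(Q)$, matching simple perverse sheaves up to a common shift. It remains to show that $D^b_{G'\times B}(Q)$ is not formal.

The invariant closed subvarieties $Q_\pm=\{c=0,\ a=\pm fz\}$ are $\mathbb P^1$-bundles $q_\pm:Q_\pm\to Y$, with fibre coordinates $[b:z]$. Their intersection is
$$Z=Q_+\cap Q_-=R_1\cup R_2\cup R_\infty,$$
where $R_i=q_+^{-1}\Omega_i=q_-^{-1}\Omega_i$ and $R_\infty=\{a=c=z=0\}$.

Let $N_\pm$ be $q_\pm^*N$ extended by zero to $Q$. These are semisimple complexes, and $\mathcal H=\mathcal Hom(N_+,N_-)$ is supported on $Z$. In particular $H_Z(N_+,N_-)=H_Q(N_+,N_-)$.

Put $R=R_1\cup R_2$, with projection $q:R\to\Omega$, and put $\mathcal K=i_\Omega^!\mathcal Hom(N,N)$. Smooth base change gives
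$$i_R^!\mathcal H\cong\mathcal Hom(q^*i_\Omega^*N,\ q^*i_\Omega^!N)\cong q^*\mathcal K.$$
On the open set $z\neq0$, both $Z$ and $R$ restrict to the same $\mathbb A^1$-bundle $R^\circ\to\Omega$. Restricting to this open set and forgetting $B$-equivariance defines a map
$$\rho:H_Q(N_+,N_-)\to H^\bullet_{G'}(R^\circ,q^*\mathcal K)\cong H^\bullet_{G'}(\Omega,\mathcal K)=H_\Omega(N,N).$$
It has three properties.

- It is surjective. A section is given by pulling back along $q$ and then applying $i_{R*}i_R^!\mathcal H\to\mathcal H$.
- It kills the image of $H_{R_\infty}(N_+,N_-)$, since $R_\infty$ lies in $\{z=0\}$.
- For $i=1,2$, it sends the image of $H_{R_i}(N_+,N_-)$ into the image of $H_{\Omega_i}(N,N)$. This follows from homotopy invariance with supports for $R^\circ\to\Omega$.

Suppose $D^b_{G'\times B}(Q)$ were formal. By Lemma 1, $H_Q(N_+,N_-)$ would be spanned by morphisms factoring through shifts of simple perverse sheaves supported on $Z$. The group is connected, so each such sheaf has irreducible support. That support lies in $R_1$, $R_2$ or $R_\infty$.

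Thus $H_Q(N_+,N_-)$ would be spanned by the images of $H_{R_1}$, $H_{R_2}$ and $H_{R_\infty}$. Applying $\rho$ would make the map in (5) surjective, which is a contradiction. ∎
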